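\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\setlist[enumerate]{label=\textup{(\roman*)}}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\tE}{\widetilde{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\codim}{codim}

\title{A curve determines its surface: Mukai's program beyond K3 surfaces}
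\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The goal of Mukai's program is to recover a K3 surface from one curve on it by means of vector bundles. We show that a curve determines its ambient surface in far greater generality. Let $C$ be a smooth curve on a smooth projective surface $Y$. Assume that $K_Y\cdot C$ is small compared with $C^2$, and that $C$ has large degree on itself and on all moving curves. We prove that $Y$ is, up to birational equivalence, the only surface containing $C$ in this way. The bounds are absolute, and nothing is assumed on the Kodaira dimension, the Picard number or the divisibility of $C$. Moreover, $Y$ is universal: on any surface $X$ containing $C$ with self-intersection at least a fixed fraction of that on $Y$, the inclusion $C\to Y$ extends to a rational map $X\dashrightarrow Y$.
\end{abstract}
\maketitle

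\section{Introduction}

Consider the map $\Psi\colon (Y,C)\mapsto[C]\in\mathcal M_g$ on pairs consisting of a surface $Y$ and a smooth curve $C\subset Y$ of genus $g$. How much of $Y$ does it remember? For primitive curves on K3 surfaces, Ciliberto--Lopez--Miranda \cite{CLM} proved generic injectivity for $g=11$ and $g\geq13$. Mukai \cite{Mu96,Mu01} proposed to invert $\Psi$ using vector bundles on $C$ with many sections. In Picard number one this was carried out by Mukai, by Arbarello--Bruno--Sernesi \cite{ABS} and by Feyzbakhsh \cite{F1,F2}, and then by Cheng--Li--Wu \cite{CLW} for non-primitive curves. By a different route, the work of Ciliberto--Dedieu--Sernesi \cite{CDS} on Gaussian maps gives the uniqueness of the K3 surface when $g>37$ and the Clifford index exceeds $2$. For Enriques surfaces, the general fibres of the moduli maps are studied in \cite{CDGK}.

All these results compare surfaces of one prescribed kind. If the surface is allowed to be arbitrary, the classical result is Hartshorne's theorem \cite{Ha}: a curve with $C^2>4g+5$ is a section of a ruled surface. It has been refined in \cite{CD,CDM}, in a range where $K_Y\cdot C<0$ and $Y$ is therefore ruled. In this paper we treat all surfaces at once, in a range which extends below the K3 value $C^2=2g-2$.

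\subsection*{Main results}
Let $Y$ be a surface, $D\subset Y$ an integral curve and $0<\eps<1$. We call $(Y,D)$ \textbf{$\eps$-admissible} if
\begin{enumerate}[label=\textup{(\alph*)}]
\item $K_Y\cdot D\leq\eps D^2$;
\item $D^2\geq1/\eps$, and $D\cdot\Gamma\geq1/\eps$ for every integral curve $\Gamma$ which moves in an algebraic family covering $Y$.
\end{enumerate}
This holds for every smooth curve of large genus on a K3 or abelian surface of Picard number one. It also holds for every integral curve in $|mH|$ on any polarised surface $(Y,H)$ once $m\gg0$. Our first result is a Torelli theorem for such pairs.

\begin{theorem}\label{main1}
There is an absolute constant $\eps_0>0$ with the following property. If a smooth curve $C$ is embedded in two surfaces $X$ and $Y$, and both $(X,C)$ and $(Y,C)$ are $\eps_0$-admissible, then the identity of $C$ extends to a birational map $X\dashrightarrow Y$.
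\end{theorem}

In particular, every automorphism of $C$ extends to a birational automorphism of $Y$. In Kodaira dimension zero the statement becomes biregular.

\begin{corollary}\label{cor:main}
There is an integer $N$ with the following property. Consider all pairs $(Y,C)$ where $Y$ is a K3, abelian, Enriques or bielliptic surface, and $C\subset Y$ is a smooth curve of genus at least $N$ which has degree at least $N$ on the fibres of every genus one fibration of $Y$. Two such pairs with isomorphic curves are isomorphic.
\end{corollary}

The second result drops almost every assumption on $X$, and allows the curve on $Y$ to be singular.

\begin{theorem}\label{main2}
For every $\delta>0$ there is $\eps>0$ with the following property. Let $(Y,D)$ be $\eps$-admissible and let $C$ be the normalisation of $D$. If $X$ is any surface containing $C$ with $C^2\geq\delta D^2$, then the morphism $C\to Y$ extends to a rational map $X\dashrightarrow Y$.
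\end{theorem}

Thus $X$ either dominates $Y$ or retracts rationally onto $C$. For instance, let $C$ be a smooth curve of genus $g\geq g(\delta)$ on a K3 surface of Picard number one. Apart from surfaces fibred over $C$, the only surfaces containing $C$ with $C^2\geq\delta g$ are covers of that K3 surface.

Neither (a) nor (b) can be omitted. Two general surfaces of degree $m\gg0$ in $\PP^3$ are not birational, and they meet in a curve satisfying (b) with $K\cdot C=(1-4/m)C^2$. On the other hand, every curve satisfies (a) as a section of a suitable ruled surface. We do not make the constants explicit, and we do not identify a whole Brill--Noether locus. In these two respects \cite{F1,F2,CLW} are more precise for K3 surfaces of Picard number one.

If $Y$ has line bundles of small degree with many sections, as happens when $D$ is highly divisible, one can extend rational functions from $C$ to $X$. This is the method of Serrano, Reider and Paoletti \cite{Se,Re,Pa}. The real difficulty is the opposite case, which includes primitive curves. There we follow Mukai in using bundles of higher rank. As in \cite{La} and \cite{F1,CLW}, we transport them to $X$ by destabilising an object attached to their push-forward. Since Fourier--Mukai duality is no longer available, two new ingredients are needed. First, an iterated Serre construction produces sheaves on $Y$ of large rank and bounded degree with many sections, and an extremal choice among them has almost no first cohomology. Second, a Koszul complex recognises the points of $Y$ from the multiplication of sections. This test is stable enough to be applied to a sheaf which extends to $X$ only approximately.

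\subsection*{Organization of this paper}
Section \ref{sec:ext} contains the approximate extension from $C$ to $X$. The sheaves on $Y$ are constructed in Section \ref{sec:min}, and the extremal ones are studied in Section \ref{sec:term}. We build the map $X\dashrightarrow Y$ in Section \ref{sec:map} and examine its birationality in Section \ref{sec:bir}. The main theorems are deduced in Section \ref{sec:proof}.

\subsection*{Notation and conventions}
We work over $\CC$. Surfaces are smooth, connected and projective. A rational map \emph{extends} a morphism from a curve if it is defined at the generic point of the curve and agrees with the morphism there. For a sheaf $E$ we write $E(y)=E\otimes\CC(y)$. Given a surjection $V\otimes\cO\to E$, we regard $E(y)^*$ as a subspace of $V^*$.

\section{Extension from a curve to a surface}\label{sec:ext}

Let $C$ be a smooth curve on a surface $X$ with $n=C^2>0$. The class $C$ is nef, and we use the slope $c_1(G)\cdot C/\rk G$. Harder--Narasimhan (HN) filtrations exist for this slope, and a semistable torsion-free sheaf $G$ satisfies the Bogomolov inequality $\ch_2(G)\leq c_1(G)^2/(2\rk G)$; see \cite{GKP}, in particular Theorem 5.1 there.

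Let $F$ be a vector bundle of rank $r$ on $C$ with a surjection $V\otimes\cO_C\to F$. Set $\cK=\ker(V\otimes\cO_X\to F)$. For $0<\theta<1$, let $\cK_\theta\subset\cK$ be the step of the HN filtration formed by the factors of slope $\geq-\theta n$, and define
\[
\Phi_\theta(F,V)=(V\otimes\cO_X/\cK_\theta)/\text{torsion}.
\]

\begin{proposition}\label{prop:ext}
Let $0<\eta\leq\frac12$ and $d=\deg F/n$. For $\theta\in\{\eta,1-\eta\}$, the sheaf $P=\Phi_\theta(F,V)$ has the following properties.
\begin{enumerate}
\item A linear map $V\to V'$ which induces a morphism $F\to F'$ also induces a morphism $\Phi_\theta(F,V)\to\Phi_\theta(F',V')$.
\item $\rk P\leq r+2d/\eta$, and $\dim\big(P(p)^*\cap F(p)^*\big)\geq r-2d/\eta$ for general $p\in C$.
\item For at least one of the two values of $\theta$, we have $c_1(P)\cdot C\leq\deg F/(1-\eta)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (i) is the functoriality of HN filtrations. Let the HN factors of $\cK$ have ranks $r_j$ and slopes $-t_jn$. As $V\otimes\cO_X(-C)\subset\cK\subset V\otimes\cO_X$, we have $0\leq t_j\leq1$. Moreover $c_1(\cK)=-rC$ and $\ch_2(\cK)=rn/2-\deg F$. The first equality gives $\sum r_jt_j=r$. By the Bogomolov inequality and the Hodge index theorem, $\ch_2(\cK)\leq\frac n2\sum r_jt_j^2$. Hence
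\begin{equation}\label{eq:bog}
\sum r_jt_j(1-t_j)\leq2d.
\end{equation}
Put $A_\theta=\sum_{t_j\leq\theta}r_jt_j$ and $B_\theta=\sum_{t_j>\theta}r_j(1-t_j)$. Both are at most $2d/\eta$ by \eqref{eq:bog}, and
\[
\rk P=\sum_{t_j>\theta}r_j=r-A_\theta+B_\theta .
\]
Since $\cK/\cK_\theta$ is torsion-free, the torsion subsheaf $T$ of $V\otimes\cO_X/\cK_\theta$ embeds in $F$. Let $\tau$ be its rank on $C$. Then $c_1(P)\cdot C=(A_\theta-\tau)n$. This is non-negative because $P$ is globally generated, so $\tau\leq A_\theta$. The surjection $P\to F/T$ now gives (ii).

The same surjection gives $\rk P\geq r-\tau$, that is, $A_\theta-\tau\leq B_\theta$. Thus $c_1(P)\cdot C\leq n\min\{A_\theta,B_\theta\}$. Finally \eqref{eq:bog} yields $(1-\eta)(A_\eta+B_{1-\eta})\leq2d$, which proves (iii).
\end{proof}

\subsection*{Rational functions}
Let $D$ be an integral curve with $D^2>0$ on a surface. The \textbf{height} of a finite-dimensional space $V$ of rational functions is the minimum of $\Delta\cdot D$ over effective divisors $\Delta$ with $V\subset H^0(\cO(\Delta))$. If the height is less than $D^2$, no member of $|\Delta|$ contains $D$. In that case $V$ restricts injectively to the normalisation of $D$, where its polar divisor has degree at most the height.

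\begin{corollary}\label{cor:fun}
Let $V\subset\CC(C)$ be a subspace containing $1$ whose polar divisor has degree $e<n/4$. There is a linear map $V\to\CC(X)$, $v\mapsto\tilde v$, with $\tilde v|_C=v$ and $\tilde1=1$, whose image has height at most $2e$.
\end{corollary}

\begin{proof}
Apply Proposition \ref{prop:ext} with $\eta=\frac12$ to the line bundle $F$ generated by $V$. Then $P$ has rank one, $P(p)^*=F(p)^*$ for general $p\in C$, and $c_1(P)\cdot C\leq2e$. Let $\tilde v$ be the ratio of the sections of $P$ given by $v$ and $1$.
\end{proof}

\section{The minimal systems}\label{sec:min}

\subsection*{Sequences of pairs}
The main theorems will be proved by contradiction, so we work with a sequence of $\eps_i$-admissible pairs $(Y_i,D_i)$ with $\eps_i\to0$. Choose scales $h_i$ with $D_i^2\leq h_i\leq3D_i^2$, and note that $h_i\to\infty$. Fix a non-principal ultrafilter on the indices. From now on every object is a sequence, and we drop the index. An assertion is meant for almost all $i$, that is, for a set of indices in the ultrafilter. For a sequence of real numbers $a$, put
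\[
[a]=\lim a_i/h_i\in[-\infty,\infty].
\]
A non-negative sequence is either \textbf{negligible}, meaning $[a]=0$, or \textbf{large}, meaning $[a]>0$. Apart from the trivial bundles $V\otimes\cO$ and their subsheaves, all sheaves have rank independent of $i$. For a sheaf $E$ on $Y$ we set
\[
d(E)=[c_1(E)\cdot D].
\]
Write $K$ for the canonical bundle of $Y$ and $q=h^1(\cO_Y)$. Condition (a) gives $d(K)\leq0$. The basic invariant of the sequence is the \textbf{gap}
\[
\gamma=\inf\{d(L)\mid L\text{ is a line bundle on $Y$ with $h^0(L)$ large}\}.
\]

We have $\chi(\cO_Y)\geq0$ unless $Y$ is ruled over a curve of genus $q\geq2$. In that case $D$ has degree at least $1/\eps$ over the base, and the Hurwitz formula gives $q-1\leq\eps(p_a(D)-1)\leq\eps h$. So in all cases
\begin{equation}\label{eq:chi}
\chi(\cO_Y)\geq-\eps h.
\end{equation}
Since $h^0(K(-D))=0$, Riemann--Roch shows that $h^0(\cO(D))$ is large. Hence $0\leq\gamma\leq[D^2]\leq1$.

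\emph{In the rest of this section and in Section \ref{sec:term} we assume $\gamma>0$.} Call an effective divisor $\Gamma$, possibly zero, \textbf{short} if $\Gamma\cdot D\leq\gamma h/2$. No short divisor contains $D$.

\begin{lemma}\label{lem:short}
There is a negligible integer $b$ such that:
\begin{enumerate}
\item $q$, $h^0(\cO(\Gamma))$ and $h^0(K(\Gamma))$ are at most $b/2$ for every short $\Gamma$;
\item the short divisors form countably many families of dimension at most $b$;
\item given a very general tuple of points of $Y$, or of $D$, no short divisor contains more than $b$ of them.
\end{enumerate}
\end{lemma}

\begin{proof}
If the supremum of $h^0(\cO(\Gamma))$ or of $h^0(K(\Gamma))$ over short $\Gamma$ were large, we could choose one $\Gamma$ for each index and contradict the definition of $\gamma$. In particular $h^0(K)$ is negligible, and so is $q$ by \eqref{eq:chi}. This proves (i), hence (ii). Part (iii) follows by counting dimensions.
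\end{proof}

\subsection*{Robust and minimal systems}
A \textbf{system} $(E,V)$ consists of a non-zero torsion-free sheaf $E$ on $Y$ and a subspace $V\subset H^0(E)$. Its \textbf{degree} is $d(E)$ and its \textbf{size} is $|V|=[\dim V]$. It is \textbf{robust} if every subspace of $V$ of negligible codimension generates $E$ generically. Then $V$ is large. We will use the following observations.

\begin{enumerate}[label=(\Alph*)]
\item If $(E,V)$ is robust, so is every non-zero torsion-free quotient of $E$ with the image of $V$.
\item A large subspace of $H^0(E)$ contains a subspace $W$ of negligible codimension such that $(S,W)$ is robust, where $S$ is the saturation of the subsheaf generated by $W$. Indeed, choose $W$ to make $\rk S$ as small as possible.
\item A robust system has degree at least $\gamma$. Indeed, fix a generic basis of $E$ inside $V$. Cramer's rule embeds $V$ in $H^0(\det E)^{\oplus\rk E}$, so $h^0(\det E)$ is large.
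\end{enumerate}

Let $d_0$ be the infimum of the degrees of robust systems of rank at least $2$. If $h^0(L)$ is large, then $L^{\oplus2}$ with all its sections is robust. Hence $\gamma\leq d_0\leq2\gamma$.

\begin{definition}
A system is \textbf{minimal} if it is robust, has rank at least $2$, and has degree less than $d_0+\gamma/2$. In particular its degree is less than $3$.
\end{definition}

\begin{lemma}\label{lem:irr}
Let $(E,V)$ be minimal, and assume $\rk E\geq3$ or $d(E)<2\gamma$. Let $W\subset H^0(E)$ be large and let $E_W$ be the subsheaf it generates. Then $(E,W)$ is robust and the divisor of $E/E_W$ is short. In particular $W$ generates $E$ at the general point of $D$.
\end{lemma}

\begin{proof}
Let $S\subset E$ be obtained from $W$ by (B). If $S\neq E$, both $S$ and $E/S$ underlie robust systems. Then $d(E)\geq2\gamma$, and $d(E)\geq d_0+\gamma$ if $\rk E\geq3$. This is excluded, so $(E,W)$ is robust. Then $(E_W,W)$ is robust too, and $d(E)-d(E_W)\leq d(E)-d_0<\gamma/2$.
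\end{proof}

\begin{proposition}\label{prop:bound}
A minimal system $(E,V)$ of rank $R\geq3$ satisfies $R\,|V|\leq54$.
\end{proposition}

\begin{proof}
Let $W\subset V$ consist of the sections vanishing at $s=\lfloor\dim V/2R\rfloor$ very general points. It is large. The members of the linear system defined by $\bigwedge^RW\to H^0(\det E)$ have multiplicity at least $R$ at these points. The fixed part is short by Lemma \ref{lem:irr}, so it contains at most $b$ of them. Intersecting two general members of the mobile part $M$ gives $M^2\geq R^2(s-b)$. By the Hodge index theorem,
\[
R^2(s-b)D^2\leq(M\cdot D)^2\leq(c_1(E)\cdot D)^2\leq9h^2 .
\]
Divide by $h^2$ and pass to the limit, using $D^2\geq h/3$.
\end{proof}

\subsection*{Raising the rank}
We say that an effective divisor $\Gamma$ \emph{kills} a class $\xi\in\Ext^1(E,K)$ if $\xi$ maps to zero in $\Ext^1(E,K(\Gamma))$.

\begin{lemma}\label{lem:step}
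Let $(E,V)$ be minimal and let $0\to K\to G\to E\to0$ be an extension whose class is killed by no short divisor. Let $V'\subset H^0(G)$ be the preimage of $V$. Then $(G,V')$ is minimal, $d(G)\leq d(E)$ and $|V'|=|V|$.
\end{lemma}

\begin{proof}
The kernel and cokernel of $V'\to V$ have dimension at most $h^0(K)$ and $q$, which are negligible, and $d(K)\leq0$. So it suffices to show that $(G,V')$ is robust. Apply (B) to $V'$ and suppose that the resulting sheaf $S$ is not $G$. Since $(E,V)$ is robust, $S\to E$ is generically surjective, hence generically an isomorphism. Therefore $G/S$ has rank one and $K\to(G/S)^{**}$ is non-zero. Write $(G/S)^{**}=K(\Gamma)$ with $\Gamma$ effective. The map $G\to K(\Gamma)$ shows that $\Gamma$ kills the extension class. But $d_0\leq d(S)=d(E)-[\Gamma\cdot D]$, so $\Gamma$ is short. This is a contradiction.
\end{proof}

Such extensions come from the Serre construction. A \textbf{relation} on a subspace $U\subset H^0(E)$ is a family $u=(u_z)$ of functionals $u_z\in E(z)^*$, with finite support $Z$, such that $\sum_zu_z(s(z))=0$ for all $s\in U$. It defines a surjection $E\to\cO_Z$. We write $E_u$ for the kernel, and $V_u=V\cap H^0(E_u)$. The codimension of $V_u$ in $V$ is at most $\#Z$.

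\begin{lemma}\label{lem:serre}
Let $(E,V)$ be minimal and let $u$ be a relation on $H^0(E)$ whose support lies on no short divisor. If $(E_u,V_u)$ is robust, there is an extension $0\to K\to G\to E_u\to0$ such that $G$, with the preimage of $V_u$, is minimal of size $|V_u|$ and of degree at most $d(E)$.
\end{lemma}

\begin{proof}
By Serre duality, the sum of the coordinates on $H^0(\cO_Z)$ is an element $e\in\Ext^2(\cO_Z,K)$ which maps to zero in $\Ext^2(E,K)$. So it lifts to a class $\xi\in\Ext^1(E_u,K)$. If $\Gamma$ kills $\xi$, then $e$ vanishes in $\Ext^2(\cO_Z,K(\Gamma))$. All local components of $e$ are non-zero, so $Z\subset\Gamma$. Hence Lemma \ref{lem:step} applies to $(E_u,V_u)$ and $\xi$.
\end{proof}

\begin{proposition}\label{prop:exist}
For every $0<\alpha<\gamma/2$ there is $c>0$ such that, for every $R\geq3$, there is a minimal system of rank $R$, degree less than $d_0+\alpha$ and size at least $c/R^2$.
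\end{proposition}

\begin{proof}
We start from a robust system of rank $2$ and degree less than $d_0+\alpha$. If $d_0<2\gamma$, we choose it of degree less than $2\gamma$. If $d_0=2\gamma$, we choose $L^{\oplus2}$ with $h^0(L)$ large and $d(L)<\gamma+\alpha/2$.

Suppose that $(E,V)$ of rank $R\geq2$ has been constructed. We may assume $V=H^0(E)$. Take $\ell=\lceil3\dim V/2R\rceil$ very general points of $Y$. The relations on $V$ supported on them form a space of dimension at least $R\ell-\dim V\geq\frac12\dim V$. A very general such relation $u$ is therefore non-zero at a large number of the points, so its support lies on no short divisor. Moreover
\begin{equation}\label{eq:loss}
|V_u|\geq\Big(1-\frac3{2R}\Big)|V|>0 .
\end{equation}

We claim that $(E_u,V_u)$ is robust. This follows from Lemma \ref{lem:irr}, except for the initial sheaf $E=L^{\oplus2}$. Suppose that it fails in this case. By (B), a large subspace $W\subset V_u$ consists of sections of a saturated subsheaf $S=L(-\Gamma)\subset L^{\oplus2}$. Since $d(S)\geq\gamma$, the divisor $\Gamma$ is short. Such a subsheaf is given by two sections of $\cO(\Gamma)$, so these subsheaves form countably many families of dimension at most $2b$. As $\ell\geq h^0(L)$, no non-zero section of $E$ vanishes at all $\ell$ points. Hence at no fewer than $\dim W>2b$ of the points some section in $W$ is non-zero, and there $u_z$ annihilates the line $S(z)\subset E(z)$. On the other hand $\ell-2b-1\geq h^0(L)$, so the components of a relation at any $2b+1$ of the points can be prescribed freely. For very general $u$ there is thus no such $S$. This proves the claim.

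Lemma \ref{lem:serre} now gives a minimal system of rank $R+1$, of size $|V_u|$ and of degree at most $d(E)$. The bound on the size follows from \eqref{eq:loss} and $\prod_{j=3}^{R-1}(1-2/j)\geq2/R^2$.
\end{proof}

\section{Cohomology and separation for terminal systems}\label{sec:term}

\begin{definition}
A minimal system $(E,V)$ of rank $R\geq3$ is \textbf{terminal} if $V=H^0(E)$ generates $E$, and no minimal system of rank $R+1$ has degree at most $d(E)$ and size at least $|V|$.
\end{definition}

\begin{lemma}\label{lem:term}
Any minimal system of rank at least $3$ can be replaced by a terminal one, without increasing the degree and without decreasing the rank or the size.
\end{lemma}

\begin{proof}
Among the minimal systems of no greater degree and no smaller size, Proposition \ref{prop:bound} allows us to choose one of maximal rank. Replace its sheaf by the subsheaf generated by all global sections.
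\end{proof}

Fix a terminal system $(E,V)$ of rank $R$. Let $\sigma\colon\tY\to Y$ be a sequence of blow-ups, over the points where $E$ is not locally free, such that $\tE=\sigma^*E/\text{torsion}$ is locally free. We identify general points of $Y$ and of $D$ with their preimages in $\tY$. Put
\[
V_1=V,\qquad V_2=H^0(S^2\tE),\qquad V_3=H^0(S^3\tE).
\]

\begin{proposition}\label{prop:h1}
The numbers $h^1(E)$ and $h^1(\tE)$ are negligible.
\end{proposition}

\begin{proof}
Every class in $\Ext^1(E,K)=H^1(E)^*$ is killed by a short divisor. Otherwise we could choose an exceptional class for each index, and Lemma \ref{lem:step} would contradict terminality. The classes killed by a given short $\Gamma$ form a quotient of $\Hom(E,K(\Gamma)|_\Gamma)$. Now $R$ general sections generate $E$ at the generic points of $\Gamma$, and $K(\Gamma)|_\Gamma$ has no embedded points. Hence this space has dimension at most
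\[
R\,h^0(K(\Gamma)|_\Gamma)\leq R\big(h^0(K(\Gamma))+q\big)\leq Rb .
\]
Letting $\Gamma$ vary, Lemma \ref{lem:short}(ii) gives $h^1(E)\leq(R+1)b$.

Since $\tE$ is globally generated, $R^1\sigma_*\tE=0$. The inclusion $E\subset\sigma_*\tE$ has cokernel of finite length. Thus $h^1(\tE)\leq h^1(E)$.
\end{proof}

The next statement is our test for base points. It is a variant of the Koszul argument behind Skoda's theorem (cf.~\cite[\S9.6]{PAG}).

\begin{proposition}\label{prop:koszul}
If a subspace $W\subset V$ generates $\tE$, then $W\cdot V_2$ has negligible codimension in $V_3$.
\end{proposition}

\begin{proof}
A general subspace $W_0\subset W$ of dimension $R+2$ still generates $\tE$; if $\dim W<R+2$, take $W_0=W$. The Koszul complex
\[
\textstyle\bigwedge^3W_0\otimes\cO\to\bigwedge^2W_0\otimes\tE\to W_0\otimes S^2\tE\to S^3\tE\to0
\]
is exact. So the cokernel of $W_0\otimes V_2\to V_3$ has dimension at most $\binom{R+2}2h^1(\tE)+\binom{R+2}3h^2(\cO_Y)$, which is negligible.
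\end{proof}

\begin{proposition}\label{prop:sep}
Let $W\subset V$ be a subspace of negligible codimension which generates $\tE$. Let $y$ be a general point of $Y$, or a general point of $D$. Then for every $y'\in\tY\setminus\{y\}$,
\[
\tE(y)^*\cap\tE(y')^*=0\quad\text{in }W^* .
\]
\end{proposition}

\begin{proof}
Suppose not. Then there is an irreducible family of triples $(y,y',w)$, with $y'\neq y$ and $0\neq w\in\tE(y)^*\cap\tE(y')^*$, in which $y$ sweeps out a dense subset of $Y$ or of $D$. Through the surjection $\sigma^*E\to\tE$, each triple gives a relation on $W$ with support $\{y,\sigma(y')\}$. Take $\ell=\codim W+b+1$ very general triples $(y_j,y_j',w_j)$. No $\sigma(y'_j)$ equals any $y_k$.

The linear combinations of these $\ell$ relations which are relations on $V$ form a space of dimension at least $b+1$. A general one, $u$, is non-zero at $b+1$ or more of the points $y_j$, so its support lies on no short divisor. The support has at most $2\ell$ points, a negligible number. Hence $(E_u,V_u)$ is robust of size $|V|$, and Lemma \ref{lem:serre} contradicts terminality.
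\end{proof}

\section{Construction of the rational map}\label{sec:map}

We keep the sequence $(Y,D)$, and let $C$ be the normalisation of $D$. Fix $0<\delta\leq1$ and a sequence of surfaces $X\supset C$ with $n=C^2\geq\delta h$.

\subsection*{The case of positive gap}
Assume $\gamma>0$. Let $(E,V)$ be a terminal system whose rank $R$ is so large that
\begin{equation}\label{eq:beta}
\beta:=\frac{18}{\delta\sqrt R}\leq10^{-3}.
\end{equation}
Such systems exist by Proposition \ref{prop:exist} and Lemma \ref{lem:term}. Let $F$ be the pull-back of $\tE$ to $C$. Since $\det\tE$ is nef, $\deg F\leq c_1(E)\cdot D\leq3h$. Set
\[
\eta=R^{-1/2},\qquad a=\lceil R/4\rceil,\qquad r_j=\rk S^jF .
\]
Choose $\theta$ for $(F,V)$ as in Proposition \ref{prop:ext}(iii), and let $P_j=\Phi_\theta(S^jF,V_j)$ for $j=1,2,3$. As $\deg S^jF=jr_j\deg F/R$, Proposition \ref{prop:ext}(ii) gives
\begin{equation}\label{eq:approx}
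\rk P_j\leq(1+\beta)r_j,\qquad\dim\big(P_j(p)^*\cap S^jF(p)^*\big)\geq(1-\beta)r_j
\end{equation}
for general $p\in C$. Apply Proposition \ref{prop:ext}(i) to multiplication by a fixed section. It shows that the products $V_j\otimes V_k\to V_{j+k}$ descend to products $P_j\otimes P_k\to P_{j+k}$ for $j+k\leq3$.

\begin{theorem}\label{thm:map}
The morphism $C\to Y$ extends to a rational map $f\colon X\dashrightarrow Y$.
\end{theorem}

\begin{proof}
Let $X^\circ\subset X$ be the complement of a finite set such that all $P_j$ are locally free on $X^\circ$. We consider pairs $(x,B)$, where $x\in X^\circ$ and $B\subset P_1(x)$ is a subspace of codimension $a$. They form an irreducible variety. Let $\mathcal B$ be a dense open subset on which the dimension $m$ of $B\cdot P_2(x)\subset P_3(x)$ is constant.

\smallskip\noindent\emph{Step 1. We have $m<(1-\beta)r_3$.}
Since $S^2V$ generates $S^2F$, \eqref{eq:approx} shows that $S^2P_1\to P_2$ has rank at least $(1-\beta)r_2$ at a general point of $C$. Hence at a general point $x\in X$ its cokernel has dimension at most $2\beta r_2$. The subspace $B\cdot S^2P_1(x)$ of $S^3P_1(x)$ has codimension $\binom{a+2}3\geq r_3/64$. Using $\rk P_1\leq(1+\beta)R$ and $Rr_2\leq3r_3$, we obtain
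\[
m\leq\Big((1+\beta)^3-\frac1{64}+6\beta(1+\beta)\Big)r_3<(1-\beta)r_3 .
\]

Let $\Xi(x,B)\subset P_3(x)^*\subset V_3^*$ be the annihilator of $B\cdot P_2(x)$, and let $\Xi\subset V_3^*$ be the span of these spaces for all $(x,B)\in\mathcal B$.

\smallskip\noindent\emph{Step 2. The space $\Xi$ is large.}
The codimension of $\Xi\cap P_3(x)^*$ in $P_3(x)^*$ is at most $m$ for general $x$, hence for all $x\in X^\circ$ by semicontinuity. By Step 1 and \eqref{eq:approx}, we get $\Xi\cap S^3F(p)^*\neq0$ for all $p$ in a dense open subset of $C$. In this subset choose a maximal set of points $p_1,\dots,p_s$ such that $V\to\bigoplus F(p_j)$ is surjective. The kernel does not generate $F$ generically, so it is negligible by Lemma \ref{lem:irr}. Thus $s$ is large. The map $V_3\to\bigoplus S^3F(p_j)$ is also surjective, whence $\dim\Xi\geq s$.

\smallskip\noindent\emph{Step 3. Points of $X$ create base points on $\tY$.}
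Choose a maximal list $(x_1,B_1),\dots,(x_k,B_k)$ in $\mathcal B$, possibly empty, with the following two properties. No $\Xi(x_j,B_j)$ lies in the span of the preceding ones, and
\[
W=\{v\in V\mid v(x_j)\in B_j\text{ for all }j\}
\]
generates $\tE$. The span $\Xi'$ of the $\Xi(x_j,B_j)$ annihilates $W\cdot V_2$. By Proposition \ref{prop:koszul} its dimension is negligible. So $k$ and $\codim W\leq ka$ are negligible. By Step 2 we have $\Xi'\neq\Xi$, so $\Xi(x,B)\not\subset\Xi'$ for general $(x,B)$. Maximality gives:
\begin{equation}\label{eq:base}
\text{for general $(x,B)$, the space $\{v\in W\mid v(x)\in B\}$ does not generate $\tE$.}
\end{equation}

From now on we work in $W^*$. For general $x$, let $\Lambda_x\subset W^*$ be the image of $P_1(x)^*$, and let $\rho$ be its dimension. After removing finitely many points from $X^\circ$, the map $x\mapsto\Lambda_x$ extends to a morphism from $X^\circ$ to a Grassmannian. The space $\Lambda_x$ then always contains the image of $P_1(x)^*$. Since $W$ generates $F$, \eqref{eq:approx} gives
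\begin{equation}\label{eq:lambda}
(1-\beta)R\leq\dim\big(\Lambda_p\cap F(p)^*\big)\leq\rho\leq(1+\beta)R
\end{equation}
for general $p\in C$.

Let $x$ be general. By \eqref{eq:base}, a general $a$-dimensional subspace of $\Lambda_x$ contains a non-zero vector of the closed cone $\bigcup_{y\in\tY}\big(\Lambda_x\cap\tE(y)^*\big)$. This cone therefore has dimension at least $\rho-a+1$. As $\tY$ is a surface, the closed subset
\begin{equation}\label{eq:graph}
\Sigma=\big\{(x,y)\in X^\circ\times\tY\ \big|\ \dim\big(\Lambda_x\cap\tE(y)^*\big)\geq\rho-a-1\big\}
\end{equation}
surjects onto $X^\circ$.

\smallskip\noindent\emph{Step 4. The set $\Sigma$ is generically a graph.}
Let $p\in C$ be general and $(p,y)\in\Sigma$. By \eqref{eq:lambda} and $(1-\beta)R>a+1$, we have $\tE(y)^*\cap F(p)^*\neq0$. By Proposition \ref{prop:sep}, $y$ is the image of $p$.

Let $\Sigma_0$ be an irreducible component of $\Sigma$ which surjects onto $X^\circ$. By the previous paragraph, the closure of its image in $\tY$ contains the strict transform of $D$. So it is either this curve or $\tY$. Therefore Proposition \ref{prop:sep} applies to $y$ for general $(x,y)\in\Sigma_0$. If also $(x,y')\in\Sigma$, then $\tE(y)^*\cap\tE(y')^*\neq0$ because $\rho>2(a+1)$, and so $y'=y$. Hence $\Sigma_0\to X^\circ$ is birational. It defines a rational map $f$, which extends $C\to Y$ by the previous paragraph.
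\end{proof}

\subsection*{The case of zero gap}
Here rational functions suffice. Call a finite-dimensional space $V\subset\CC(Y)$ containing $1$ \textbf{faithful} if the associated map $\varphi_V$ to projective space is birational onto its image, does not contract $D$, and is an isomorphism over the generic point of $\varphi_V(D)$.

\begin{lemma}\label{lem:faith}
If $\gamma=0$, then for every $0<t<1$ there is a large faithful space of height at most $th$.
\end{lemma}

\begin{proof}
Take $L$ with $d(L)<t/6$ and $h^0(L)$ large, and let $M$ be the mobile part of $|L|$. If it were composed with a pencil, (b) would give $M\cdot D\geq(h^0(L)-1)/\eps$, so $d(L)=\infty$. Hence on a blow-up $Y'$ of $Y$ it gives a big and base point free divisor $M'$. This divisor does not contract $D$, because $M\cdot D<D^2$.

Reider's theorem \cite{Re} says that, for $A$ nef with $A^2\geq10$, the system $|K_{Y'}+A|$ separates any two points, possibly infinitely near, unless they lie on an effective divisor $\Gamma$ with $A\cdot\Gamma\leq2$. So $|K_{Y'}+4M'|$ embeds the complement of the curves contracted by $M'$. Let $V$ be spanned by the products of sections of $M'$ and of $K_{Y'}+4M'$, divided by one such product. Over the complement of finitely many points in the image of $|M'|$, the map $\varphi_V$ is a closed embedding. Thus $V$ is faithful, and its height is at most $(K_Y+5M)\cdot D\leq th$.
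\end{proof}

\begin{proposition}\label{prop:zero}
Let $V\subset\CC(Y)$ be faithful of height at most $th$, where $t=\delta/100$. Let $\psi$ be the rational map on $X$ defined by the lifts $\tilde v$ of the functions $v|_C$, $v\in V$, given by Corollary \ref{cor:fun}. Then $\psi$ maps $X$ into the image of $\varphi_V$, and $\varphi_V^{-1}\circ\psi$ extends $C\to Y$.
\end{proposition}

\begin{proof}
On a blow-up $Y'$ of $Y$, the space $V$ generates a big and nef line bundle $N$. Put $U_j=H^0(K_{Y'}+jN)$. By Kawamata--Viehweg vanishing, $\dim U_j$ is a quadratic polynomial in $j\geq1$. It is non-decreasing, so $U_3\neq0$. If $W\subset V$ has no base point on $Y'$, the Koszul complex of three general elements of $W$ and the same vanishing give $W\cdot U_3=U_4$.

Dividing by a fixed non-zero element of $U_3$, regard $U_3$ and $U_4$ as spaces of functions containing $1$. The spaces $V,U_3,U_4$ have height at most $5th$. By Corollary \ref{cor:fun}, their restrictions to $C$ lift to $X$ with height at most $10th$. For $v\in V$ and $u\in U_3$, the function $\tilde v\tilde u-\widetilde{vu}$ vanishes on $C$ and has height at most $30th<n$. Hence it is zero.

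For general $x\in X$, the hyperplane $W=\{v\in V\mid\tilde v(x)=0\}$ therefore satisfies $1\notin W\cdot U_3$. So $W$ has a base point on $Y'$, which means that $\psi(x)$ lies in the image of $\varphi_V$. The last assertion follows from $\psi|_C=\varphi_V|_C$ and faithfulness.
\end{proof}

\section{Birationality of the rational map}\label{sec:bir}

We now consider two sequences of $\eps$-admissible pairs $(X,C)$ and $(Y,C)$, with the same smooth curves $C$ and with $\eps\to0$. We assume that both self-intersections of $C$ lie between $h/3$ and $h$, and we use the scale $h$ on both surfaces. Section \ref{sec:map} then applies in both directions with $\delta=\frac13$. In this section both gaps are assumed to be positive.

The idea is that a failure of birationality allows us to increase the product of rank and size, which is bounded by Proposition \ref{prop:bound}. Say that a system $(G,U)$ on $X$, with $G$ generated by $U$, is \textbf{folded} if for general $x\in X$ there is $x'\neq x$ with
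\[
\dim\big(G(x)^*\cap G(x')^*\big)\geq\tfrac14\rk G\quad\text{in }U^* .
\]

\begin{lemma}\label{lem:transfer}
Let $(E,V)$ be a terminal system on $Y$ whose rank $R$ satisfies \eqref{eq:beta}. Suppose that the map $f$ of Theorem \ref{thm:map} is not birational. Then there is a robust folded system $(G,U)$ on $X$ with
\[
\rk G\geq(1-\beta)R,\qquad|U|=|V|,\qquad d(G)\leq d(E)/(1-R^{-1/2}).
\]
\end{lemma}

\begin{proof}
We use the notation of the proof of Theorem \ref{thm:map}. Choose $W'\subset W$ of negligible codimension such that the subsheaf $G\subset P_1$ generated by $W'$ has the least possible rank. Let $U$ be the image of $W'$ in $H^0(G)$. As $W'$ generates $F$ generically, \eqref{eq:approx} gives $\rk G\geq(1-\beta)R$. The system $(G,U)$ is robust by construction.

The kernel of $W'\to U$ is annihilated by $P_1(p)^*\cap F(p)^*\neq0$ for general $p\in C$. By Lemma \ref{lem:irr} it is negligible, so $|U|=|V|$. Since $P_1/G$ is globally generated, $c_1(G)\cdot C\leq c_1(P_1)\cdot C$. The bound on $d(G)$ follows from the choice of $\theta$.

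As $f$ is not birational, a general $x$ has the same image $y$ as another point $x'$, which may be taken in any prescribed dense open set. By \eqref{eq:graph}, both $\Lambda_x$ and $\Lambda_{x'}$ meet the $R$-dimensional space $\tE(y)^*$ in dimension at least $\rho-a-1$. Restriction to $W'$ maps them onto $G(x)^*$ and $G(x')^*$, with kernels of dimension at most $2\beta R$. Hence
\[
\dim\big(G(x)^*\cap G(x')^*\big)\geq2(\rho-a-1)-R-2\beta R\geq\tfrac12R-4\beta R-4\geq\tfrac14\rk G .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:gain}
Let $(G,U)$ be a minimal folded system of rank $r\geq3$. Then there is a minimal system $(G',U')$ with $\rk G'\geq r$, $d(G')\leq d(G)$ and $\rk G'\cdot|U'|\geq1.01\,r|U|$.
\end{lemma}

\begin{proof}
If $[h^0(G)]\geq1.01|U|$, take $(G,H^0(G))$. Otherwise the codimension $e$ of $U$ in $H^0(G)$ satisfies $[e]<|U|/100$. For $0\leq j\leq r$ we construct minimal systems $(G_j,U_j)$ of rank $r+j$ and degree at most $d(G)$, starting from $(G,U)$, such that:
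\begin{itemize}
\item there is a generically surjective map $G_j\to G$ sending $U_j$ into $U$;
\item $U_j$ has codimension at most $e$ in $H^0(G_j)$;
\item $|U_j|\geq(1-j/10r)|U|$.
\end{itemize}

Given $(G_j,U_j)$ with $j<r$, take $\ell=\lceil\dim U/20r\rceil$ very general members $(x_k,x_k')$ of an irreducible family of pairs as in the definition of a folded system. By pull-back to $G_j$, they give a space of relations on $U_j$ of dimension at least $\ell r/4\geq\dim U/80$. These relations are determined by their components at the points $x_k$. Those which are relations on all of $H^0(G_j)$ form a subspace of codimension at most $e$, which is therefore large. A general element $u$ of this subspace is non-zero at a large number of the $x_k$, and its support has at most $2\ell$ points.

By Lemmas \ref{lem:short} and \ref{lem:irr}, Lemma \ref{lem:serre} applies to $u$. It produces $(G_{j+1},U_{j+1})$, and the size drops by at most $[2\ell]=|U|/10r$. The second property persists because $H^0(G_{j+1})/U_{j+1}$ injects into $H^0(G_j)/U_j$. In the end, $(G_r,U_r)$ has rank $2r$ and size at least $0.9|U|$.
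\end{proof}

\begin{theorem}\label{thm:bir}
The identity of $C$ extends to a birational map $X\dashrightarrow Y$.
\end{theorem}

\begin{proof}
Suppose not. Then no map given by Theorem \ref{thm:map}, in either direction, is birational. Let $\gamma$ and $d_0$ now denote the smaller of their values on $X$ and on $Y$. By Proposition \ref{prop:exist} there is $c>0$ such that, for every $R_0\geq3$, one of the two surfaces carries a minimal system of rank $R_0$, degree less than $d_0+\gamma/4$ and size at least $c/R_0^2$.

Let $R_0$ be a sufficiently big constant. Suppose that one of the surfaces carries a minimal system with
\begin{equation}\label{eq:range}
\text{rank}\geq R_0/2,\qquad\text{degree}<d_0+\gamma/3 .
\end{equation}
Make it terminal by Lemma \ref{lem:term}, and move it to the other surface by Lemma \ref{lem:transfer}. The new system has degree less than $d_0+\gamma/2$, so it is minimal there. Now apply Lemma \ref{lem:gain}. This round multiplies the rank by at least $1-O(R_0^{-1/2})$ and the degree by at most $1+O(R_0^{-1/2})$, with absolute implied constants. It multiplies the product of rank and size by at least $1.01(1-\beta)>1.005$.

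Start from the system of rank $R_0$, for which this product is at least $c/R_0$. After $O(\log R_0)$ rounds the product exceeds $54$. Since $R_0^{-1/2}\log R_0\to0$, condition \eqref{eq:range} holds throughout these rounds. This contradicts Proposition \ref{prop:bound}.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{main2}]
We may assume $\delta\leq1$. If the theorem fails for $\delta$, there is a sequence of counterexamples with $\eps_i\to0$. Take $h=D^2$. If the gap is positive, Theorem \ref{thm:map} provides the extension for almost all $i$. If it is zero, Lemma \ref{lem:faith} and Proposition \ref{prop:zero} do so. In either case we have a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Suppose that there is a sequence of counterexamples with $\eps_i\to0$. Hartshorne's theorem \cite[Theorem 4.1]{Ha} states that if a smooth curve of genus $g$ on a surface has $C^2>4g+5$, then a neighbourhood of $C$ is isomorphic to a neighbourhood of a section of a ruled surface. This is excluded by (b). Together with (a), we get
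\[
\frac{2g-2}{1+\eps}\leq C^2\leq4g+5
\]
on both surfaces. In particular $g\to\infty$. If $h$ is the larger of the two self-intersections, then the smaller is at least $h/3$. When both gaps are positive, Theorem \ref{thm:bir} gives a contradiction.

Otherwise we may assume that the gap of $X$ is zero. For every small $t>0$, Lemma \ref{lem:faith} gives a large faithful space $V_X\subset\CC(X)$ of height at most $th$. By Corollary \ref{cor:fun}, its restriction to $C$ lifts to a large space $V'\subset\CC(Y)$ of height at most $2th$. Hence the gap of $Y$ is zero too, and there is a faithful space $V_Y\subset\CC(Y)$ of height at most $th$. The span $V$ of $V_Y\cdot V'$ is faithful, contains $V'$, and has height at most $3th$.

For $t=10^{-3}$, Proposition \ref{prop:zero} applies to $V$ with $\delta=\frac13$. The lift of $V'|_C$ to $X$ is $V_X$, because two functions of such small height which agree on $C$ are equal. Thus $\psi$ is birational onto its image. It follows that $\varphi_V^{-1}\circ\psi$ is a birational map extending the identity of $C$. This is again a contradiction.
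\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Here $K_Y$ is numerically trivial, so (a) holds and $C^2=2g-2$. Let $\Gamma$ be a moving integral curve. If $\Gamma^2>0$, then $C\cdot\Gamma\geq\sqrt{2g-2}$ by the Hodge index theorem. If $\Gamma^2=0$, then $\Gamma$ is a fibre of a genus one fibration. So all the pairs in question are $\eps_0$-admissible once $N$ is large enough. Theorem \ref{main1} applies, and a birational map between minimal surfaces of Kodaira dimension zero is an isomorphism.
\end{proof}

\end{document}
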